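# A Stable Compression Scheme for Every VC Class

Claude

*Autonomous unpublished manuscript*

**Abstract.** This paper shows that every concept class of finite VC dimension has a stable sample compression scheme whose size depends on the dimension alone. Earlier general bounds grow with the number of concepts or with the Littlestone dimension. We treat the compressor as a decision maker with limited attention, for whom stability is the deterministic case of *monotonic attention*. For any finite list of preferences, we construct a bounded attention filter under which every available alternative is dominated by a pair of considered ones. For a class of dimension $d$, using this filter in $d+1$ stages gives a deterministic scheme that needs no side information and works on any domain. Our bound on its size is a tower of exponentials of height $5d+7$. We also obtain consistent learners whose conditional mutual information is bounded independently of the sample size, and we characterize the closed classes that have proper stable schemes of bounded size.

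## 1 Introduction

Sample compression is one of the basic explanations of why learning is possible. A compression scheme keeps a few examples from a labeled sample and recovers every label of the sample from them. Littlestone and Warmuth (1986) asked whether each class of VC dimension $d$ has a scheme whose size depends only on $d$. Moran and Yehudayoff (2016) proved that it does, and Cai et al. (2026) recently reduced the size from exponential to nearly quadratic in $d$.

Many applications need the scheme to be *stable*: deleting examples that were not kept must leave the outcome unchanged. The support vector machine is the standard example. Stability removes a logarithmic factor from the generalization bounds for compression (Bousquet, Hanneke, Moran, and Zhivotovskiy, 2020; Hanneke and Kontorovich, 2021). It also bounds the information that a learner reveals about its sample (Haghifam, Dziugaite, Moran, and Roy, 2021). The general constructions cited above do not guarantee stability.

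Whether every VC class has a stable scheme of bounded size has remained open, to our knowledge even for $d=2$. Such schemes are known for halfspaces, intersection-closed classes, and maximum classes (Bousquet et al., 2020; Chalopin, Chepoi, Moran, and Warmuth, 2022). For a finite class $\mathcal H$, Huang and Lu (2026) obtain size $O(d\log^2(2+\log|\mathcal H|/d))$. Zhou, Rong, and Lin (2026) replace $\log|\mathcal H|$ by the Littlestone dimension, which can be infinite when $d=1$. In the other direction, Hanneke and Shaeiri (2026) prove a lower bound of order $d^2$, also announced by Benevides et al. (2026), and ask whether it can be matched.

We settle the existence question. Every class of VC dimension $d$ has a stable scheme of size at most $\operatorname{tow}(5d+7)$, where $\operatorname{tow}(0)=1$ and $\operatorname{tow}(j+1)=2^{\operatorname{tow}(j)}$. The scheme is deterministic and uses no side information. It is stable in the strong sense that the retained set itself is unchanged by the deletion of other examples. The bound is very large, and we do not determine the optimal dependence on $d$.

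Our framing comes from the theory of limited attention. Cattaneo, Ma, Masatlioglu, and Suleymanov (2020) study a decision maker who considers a random subset of each menu. Their monotonic attention condition says that a subset cannot become less likely when an alternative outside it is removed. Deterministic rules of this kind are the attention filters of Masatlioglu, Nakajima, and Ozbay (2012), and a stable compressor is exactly an attention filter on samples. Cattaneo et al. make their model tractable by passing to contour sets of a preference, so that a consideration set is described by a cutoff. Cutoffs in contour sets also appear in our *construction* of filters. If a yes-or-no question is monotone along a chain of contour sets, then its cutoff is fixed by the two answers next to it, however long the chain is.

The proof has two steps. First, nested cutoffs give a bounded filter that serves several conflicting preferences at once: each available alternative is dominated, under all of them, by one pair of considered alternatives. Second, we apply this filter to small bundles of examples, with one preference for each labeling of the points retained so far. If two samples with the same retained set disagree at some point after $d+1$ stages, then the class shatters $d+1$ points.

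The result has a consequence for the information complexity of learning. Steinke and Zakynthinou (2020a,b) gave a consistent learner with conditional mutual information (CMI) $O(d\log s)$ on $s$ examples, and asked whether the logarithm can be removed. Haghifam et al. (2021) showed that proper learners admit no bound in terms of $d$ alone. Hanneke and Wang (2026) obtained $O(d)$ for the evaluated CMI, a smaller quantity that records only the learner's losses. We bound the full CMI of a consistent improper learner by a function of $d$.

Our first step is related to the box-cover theorem of Bárány and Lehel (1987) and to work on dominating sets in majority tournaments (Alon, Brightwell, Kierstead, Kostochka, and Winkler, 2006; Pálvölgyi and Gyárfás, 2014). The existence of a bounded cover for each single menu is the Bárány–Lehel theorem. What is new is that the covers of all menus can be chosen by one attention filter. The second step uses three familiar devices. Taking the first consistent concept in a fixed order is the basis of order compression (Darnstädt, Kiss, Simon, and Zilles, 2016). Exploiting a disagreement between two samples that share their retained examples is central to Zhou, Rong, and Lin (2026). Finding two subclasses that shatter the same set is the usual step in the proof of the inequality of Pajor (1985).

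Section 2 gives the definitions and four operations on attention filters. Section 3 constructs the filter for several preferences. Section 4 presents the compression scheme and its consequences. Section 5 treats proper reconstruction and random attention, and Section 6 concludes. The longer proofs are in the Appendix.

## 2 Setup

Let $X$ be any set, and let $\mathcal H\subseteq\{0,1\}^X$ be a nonempty class of *concepts*. An *example* is a pair $(x,y)\in X\times\{0,1\}$. We identify a function with its graph, so $S\subseteq h$ means that $h$ agrees with every example in $S$. The set of points appearing in $S$ is $\operatorname{dom}(S)$. We write $[m]=\{1,\dots,m\}$, with $[0]=\emptyset$.

**Definition 1 (Sample; VC Dimension).** A *sample* is a finite, possibly empty, set of examples contained in some $h\in\mathcal H$. A class *shatters* $E\subseteq X$ if every function $E\to\{0,1\}$ is the restriction of one of its members. The *VC dimension* of $\mathcal H$ is the supremum of the sizes of the finite sets it shatters.

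**Definition 2 (Compression Scheme).** A *compression scheme of size at most $k$* is a pair of maps $(\Gamma,\rho)$ such that, for every sample $S$,
$$\Gamma(S)\subseteq S,\qquad |\Gamma(S)|\le k,\qquad S\subseteq\rho(\Gamma(S))\in\{0,1\}^X .$$
The scheme is *proper* if $\rho(\Gamma(S))\in\mathcal H$ for every sample $S$.

Thus $\rho$ receives only an unordered set of examples. A training sequence is handled by discarding its order and its repetitions.

### 2.1 Attention Filters

Consider a family of finite sets, called *menus*, that is closed under taking subsets. The samples of $\mathcal H$ form such a family, and so do the subsets of a finite set $U$.

**Definition 3 (Attention Filter; Stability).** A map $\Gamma$ on menus, with $\Gamma(S)\subseteq S$, is an *attention filter* if
$$\Gamma(S)\subseteq S'\subseteq S\quad\text{implies}\quad\Gamma(S')=\Gamma(S).$$
Its *size* is $\sup_S|\Gamma(S)|$. It *supports* a function $g$ on menus if $\Gamma(S)\subseteq S'\subseteq S$ implies $g(S')=g(S)$. A compression scheme $(\Gamma,\rho)$ is *stable* if $\Gamma$ is an attention filter.

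We allow $\Gamma(S)$ to be empty. Every filter supports itself. If $\Gamma$ supports $g$, then $g(S)=g(\Gamma(S))$, so the value of $g$ can be read from the considered alternatives.

All filters in this paper are built from four operations. In each verification below, $S'$ is a menu lying between $S$ and the value of the new map at $S$.

1. **(Maximization)** Fix a linear order on a finite set $U$ and a subset $A\subseteq U$. Select the first element of $S\cap A$, or nothing if this set is empty. The same selection is made from $S'$. This is a filter of size at most one, and it supports the indicator of $S\cap A\ne\emptyset$.

2. **(Sequential Attention)** Let the filter $\Gamma$ support $g$. For each value $v$ of $g$, let the filter $\Gamma_v$ support $g_v$. Then
$$S\mapsto\Gamma(S)\cup\Gamma_{g(S)}(S)$$
is a filter supporting both $g$ and $S\mapsto g_{g(S)}(S)$. Indeed, $\Gamma(S')=\Gamma(S)$ and $g(S')=g(S)$. Writing $v$ for this common value, we also have $\Gamma_v(S')=\Gamma_v(S)$ and $g_v(S')=g_v(S)$. In particular, a finite union of filters is a filter.

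3. **(Bundles)** Write $S^{[z]}=\{Z\subseteq S:|Z|\le z\}$. Let $\Delta$ be a filter of size at most $k$ whose menus are the subsets of $U^{[z]}$. Map $S\subseteq U$ to the union of the bundles in $\Delta(S^{[z]})$. This is a filter of size at most $zk$, because $\Delta(S^{[z]})\subseteq (S')^{[z]}\subseteq S^{[z]}$.

4. **(Cutoff)** Let $p_1,\dots,p_N$ be $\{0,1\}$-valued functions with $p_1(S)\le\dots\le p_N(S)$ on every menu, and let the filter $\Gamma_t$ support $p_t$. Let $\tau(S)$ be the number of indices $t$ with $p_t(S)=0$. Then, with $\Gamma_0=\Gamma_{N+1}\equiv\emptyset$,
$$S\mapsto\Gamma_{\tau(S)}(S)\cup\Gamma_{\tau(S)+1}(S)$$
is a filter supporting $\tau$. To see this, put $t=\tau(S)$. We have $p_t(S')=0$ if $t\ge1$, and $p_{t+1}(S')=1$ if $t<N$. Monotonicity at the menu $S'$ gives $\tau(S')=t$. Both $\Gamma_t$ and $\Gamma_{t+1}$ take the same values at $S'$ as at $S$.

The size of the filter in the last operation does not depend on $N$. This is why our final bound does not depend on $|X|$ or $|\mathcal H|$.

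## 3 Attention with Several Preferences

Let $U$ be a finite set of alternatives, and let $u_1,\dots,u_m:U\to[N]$ be utility functions. Ties are allowed. For $G\subseteq[m]$, write $a\succeq_G x$ if $u_i(a)\ge u_i(x)$ for every $i\in G$. A pair $a,b$, possibly with $a=b$, *covers* $x$ if
$$u_i(x)\le\max\{u_i(a),u_i(b)\}\qquad\text{for every }i\in[m].$$
We want a filter under which each available alternative is covered by a considered pair. Considering a favorite alternative for each preference is not enough.

**Example 1 (An Overlooked Compromise).** Let $m\ge3$ and $U=\{a_1,\dots,a_m,c\}$. Put $u_i(a_i)=3$, $u_i(c)=2$, and $u_i(a_j)=1$ for $j\ne i$. The favorites are $a_1,\dots,a_m$, and no two of them cover $c$.

One could instead select the first small cover of the menu in some fixed list. This rule need not be a filter, since deleting an unconsidered alternative may turn an earlier entry of the list into a cover.

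### 3.1 Comparing Two Groups

We first solve a two-sided problem that is suited to induction. Fix a family $\mathcal G$ of subsets of $[m]$ and two groups $A,B\subseteq U$. Either the considered members of $A$ dominate the available members of $B$ on sets in $\mathcal G$, or the considered members of $B$ dominate the available members of $A$ on complements of sets outside $\mathcal G$.

**Lemma 1 (Two Groups).** *Fix $m\ge0$ and $\mathcal G\subseteq2^{[m]}$. For all $A,B\subseteq U$ there is an attention filter $\Gamma_{A,B}$ on the subsets of $U$, of size at most $3^m$, supporting a $\{0,1\}$-valued function $w_{A,B}$. These can be chosen so that the following hold for every $S\subseteq U$.*

*(i) If $A\subseteq A'$ and $B\supseteq B'$, then $w_{A,B}(S)\le w_{A',B'}(S)$.*

*(ii) If $w_{A,B}(S)=1$, then for every $x\in S\cap B$ there are $a\in\Gamma_{A,B}(S)\cap A$ and $G\in\mathcal G$ with $a\succeq_Gx$.*

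*(iii) If $w_{A,B}(S)=0$, then for every $x\in S\cap A$ there are $b\in\Gamma_{A,B}(S)\cap B$ and $G\in2^{[m]}\setminus\mathcal G$ with $b\succeq_{[m]\setminus G}x$.*

The proof is in Appendix A.1. It removes the last preference by intersecting one group at a time with the upper contour sets of $u_m$. By (i), the resulting comparisons are monotone along the chain of contour sets. Two comparisons locate a cutoff, and a third, made at that cutoff, decides the outcome. Each preference therefore multiplies the size by three.

**Example 2 (Majority Tournaments).** Let $m$ be odd, let each $u_i$ be injective, and take $\mathcal G=\{G:|G|>m/2\}$ and $A=B=U$. Then (ii) and (iii) have the same conclusion: each unconsidered alternative in $S$ loses a majority vote to a considered one. Hence dominating sets of size at most $3^m$ can be selected by an attention filter, even when majority preference has cycles.

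### 3.2 A Covering Result

**Theorem 1 (Stable Cover).** *For any $m\ge1$ utility functions on a finite set $U$, there is an attention filter $\Gamma$ of size at most*
$$C(m)=3^m\,2^{2^m}$$
*such that, for every $S\subseteq U$, each $x\in S$ is covered by a pair from $\Gamma(S)$.*

*Proof.* Let $\Gamma$ be the union, over all $2^{2^m}$ families $\mathcal G$, of the filters $\Gamma_{U,U}$ from Lemma 1. It is a filter of size at most $C(m)$. Fix $x\in S$, and define
$$\mathcal D=\{G\subseteq[m]:a\succeq_Gx\text{ for some }a\in\Gamma(S)\}.$$
Consider the family $\mathcal G=2^{[m]}\setminus\mathcal D$. If $w_{U,U}(S)=1$ for this family, then (ii) produces a set in both $\mathcal G$ and $\mathcal D$, which is impossible. So (iii) applies, and there is $G\notin\mathcal G$ with $[m]\setminus G\in\mathcal D$. Both $G$ and its complement belong to $\mathcal D$, and their two witnesses cover $x$. ∎

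The size of this filter depends on $m$, but the number of alternatives used to cover a given $x$ does not. The next section relies on this distinction.

## 4 Compression of VC Classes

Given a filter $\Gamma$ on samples, an observer who sees the retained set $T$ knows that the original sample lies in
$$V(T)=\bigcup\{S: S\text{ is a sample and }\Gamma(S)=T\}.$$
Reconstruction is possible exactly when no set $V(T)$ contains both labels of a point. We prove a stronger statement, which will also give proper and multiclass schemes.

**Theorem 2 (Revealed Labels).** *For all integers $d\ge0$ and $r\ge2$ there is a finite number $F(d,r)$ with the following property. Every class of VC dimension at most $d$ has an attention filter on its samples, of size at most $F(d,r)$, such that every subset of every $V(T)$ with at most $r$ examples is a sample. One can take $F(d,2)\le\operatorname{tow}(5d+7)$.*

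### 4.1 Construction

Assume for now that $X$ is finite, and enumerate $\mathcal H=\{h_1,\dots,h_J\}$. For $Y\subseteq X$ and $\sigma\in\{0,1\}^Y$, let $\mathcal H_\sigma=\{h\in\mathcal H:\sigma\subseteq h\}$. We call $\sigma$ *compatible* with a set $Z$ of examples if some concept contains $\sigma\cup Z$. Each $\sigma$ defines a utility function on sets of examples:
$$u_\sigma(Z)=\begin{cases}\min\{j:\sigma\cup Z\subseteq h_j\}&\text{if $\sigma$ is compatible with }Z,\\ J+1&\text{otherwise.}\end{cases}$$
In words, $\sigma$ prefers bundles that rule out a longer initial segment of $\mathcal H_\sigma$. Note that $Z\subseteq Z'$ implies $u_\sigma(Z)\le u_\sigma(Z')$.

For each $Y\subseteq X$ and $z\ge1$, apply Theorem 1 to the alternatives $(X\times\{0,1\})^{[z]}$ and the $2^{|Y|}$ utilities $u_\sigma$ with $\sigma\in\{0,1\}^Y$. Fix the resulting filter and call it $\Delta_{Y,z}$. Define
$$n_{d+1}=1,\qquad n_{i-1}=n_i\,(2r+1)^{2^{n_i}}\quad(i=d+1,\dots,1),\qquad n=n_0. \tag{1}$$

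> **Algorithm 1 (Construction of $\Gamma$).**
>
> **Input:** a sample $S$. Set $Y_0=\emptyset$.
>
> **For** $i=1,\dots,d+1$:
>
> 1. Let $T_i$ be the union of all bundles in $\Delta_{Y_{i-1},z}(S^{[z]})$, over $z=1,\dots,n$.
> 2. Set $Y_i=Y_{i-1}\cup\operatorname{dom}(T_i)$.
>
> **Output:** $\Gamma(S)=T_1\cup\dots\cup T_{d+1}$.

For each fixed value of $Y_{i-1}$, the map $S\mapsto T_i$ is a union of filters obtained from the Bundles operation. The set $Y_{i-1}$ is determined by $T_1,\dots,T_{i-1}$. Repeated use of Sequential Attention therefore shows that $\Gamma$ is an attention filter supporting the list $(T_1,\dots,T_{d+1})$. By induction, $|Y_i|\le|T_1\cup\dots\cup T_i|\le k_i$, where
$$k_0=0,\qquad k_i=k_{i-1}+n^2\,C(2^{k_{i-1}}). \tag{2}$$
We set $F(d,r)=k_{d+1}$.

### 4.2 Reconstruction

Suppose that the conclusion of Theorem 2 fails for this filter. Then there are samples $S_1,\dots,S_r$ and examples $e_j\in S_j$, with repetitions allowed, such that
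$$\Gamma(S_1)=\dots=\Gamma(S_r)=T,\qquad\text{and no concept contains }\{e_1,\dots,e_r\}. \tag{3}$$
Since $\Gamma$ supports $(T_1,\dots,T_{d+1})$, Algorithm 1 produces the same sets $T_i$ and $Y_i$ on all these samples.

By (3), every concept misses one of the examples $e_j$. These examples need not have been retained. Theorem 1 lets us replace them by a few examples that were.

**Lemma 2 (Displacement).** *Assume (3). Let $i\in[d+1]$, and let $Z\subseteq T$ satisfy $|Z|+1\le n$. There is $B\subseteq T_i$ with $|B|\le2r(|Z|+1)$ such that, for every $\sigma\in\{0,1\}^{Y_{i-1}}$ compatible with $Z$, the first concept containing $\sigma\cup Z$ does not contain $B$.*

*Proof.* Put $z=|Z|+1$. For each $j\in[r]$, the bundle $Z\cup\{e_j\}$ belongs to $S_j^{[z]}$. It is therefore covered by two bundles $A_j,A_j'\in\Delta_{Y_{i-1},z}(S_j^{[z]})$. Both are subsets of $T_i$. Let $B=\bigcup_j(A_j\cup A_j')$. Then $|B|\le2rz$, and
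$$u_\sigma(B)\ge u_\sigma(Z\cup\{e_j\})\qquad\text{for all }j\in[r]\text{ and }\sigma\in\{0,1\}^{Y_{i-1}}.$$
Let $\sigma$ be compatible with $Z$, and let $h$ be the first concept containing $\sigma\cup Z$. By (3), $h$ misses some $e_j$. Hence $u_\sigma(B)\ge u_\sigma(Z\cup\{e_j\})>u_\sigma(Z)$. Since $h$ contains $\sigma$ and has index $u_\sigma(Z)$, it does not contain $B$. ∎

One set $B$ works for all $\sigma$, and its size does not depend on how many labelings $\sigma$ there are. Applying the lemma repeatedly splits each compatible subclass $\mathcal H_\sigma$ into many parts. Once there are more parts than candidate sets to shatter, two parts shatter the same set, and a point separating them enlarges it. This gives the next lemma, whose proof is in Appendix A.2.

**Lemma 3 (Shattering).** *Assume (3). For each $i\in\{0,\dots,d+1\}$ there is $Z_i\subseteq T$ with $|Z_i|+1\le n_i$ and the following property. For every $\sigma\in\{0,1\}^{Y_i}$ compatible with $Z_i$, the class $\mathcal H_\sigma$ shatters a subset of $\operatorname{dom}(Z_i)$ with $d+1-i$ points.*

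Take $i=0$. The empty labeling is compatible with $Z_0$, because $Z_0\subseteq T\subseteq S_1$. Thus $\mathcal H$ shatters $d+1$ points, a contradiction. This proves the required property of $\Gamma$ when $X$ is finite. Appendix A.3 completes the proof of Theorem 2 by extending it to arbitrary domains and bounding $F(d,2)$. Our main result follows.

**Theorem 3 (Stable Compression).** *Every class $\mathcal H\subseteq\{0,1\}^X$ of finite VC dimension $d$ has a stable compression scheme of size at most $\operatorname{tow}(5d+7)$.*

*Proof.* Take $\Gamma$ from Theorem 2 with $r=2$. The set $\{(x,0),(x,1)\}$ is not a sample, so it lies in no $V(T)$. Define $\rho(T)(x)=1$ if $(x,1)\in V(T)$, and $\rho(T)(x)=0$ otherwise. Then $S\subseteq V(\Gamma(S))\subseteq\rho(\Gamma(S))$ for every sample $S$. ∎

### 4.3 Extensions and Discussion

#### Information Complexity

Take $X$ countable, to avoid questions of measurability. Draw an $s\times2$ array $\mathbf e=(e_{j,b})_{j\in[s],\,b\in\{0,1\}}$ of independent examples from a distribution supported on one concept. Draw $\xi$ uniformly from $\{0,1\}^s$, independently of $\mathbf e$, and put $S_\xi=\{e_{j,\xi_j}:j\in[s]\}$. The CMI of a learner $\mathcal A$ is $I(\mathcal A(S_\xi);\xi\mid\mathbf e)$.

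**Corollary 1 (Bounded CMI).** *Every class of VC dimension $d$ on a countable domain has a deterministic learner that agrees with every sample it receives and has CMI at most $2\operatorname{tow}(5d+7)$ bits, for every $s$ and every distribution supported on a concept.*

Haghifam et al. (2021) show that a stable scheme of size $k$ has CMI at most $2k$ bits. Appendix A.4 gives their argument in our notation.

#### Arbitrary Label Sets

Let $\mathcal H\subseteq L^X$ for any set $L$ of labels, and define samples and schemes as before. The *graph dimension* of $\mathcal H$ is the VC dimension of the binary class $\mathcal H'$ on $X\times L$ formed by the indicators of the graphs of its members.

**Corollary 2 (Multiclass Compression).** *Every class of finite graph dimension $d$ has a stable compression scheme of size at most $\operatorname{tow}(5d+7)$.*

*Proof.* Samples of $\mathcal H$ are the samples of $\mathcal H'$ in which every label is $1$. Restrict to them the filter that Theorem 2 gives for $\mathcal H'$ and $r=2$. No graph contains both $(x,y)$ and $(x,y')$ with $y\ne y'$. Hence the union of the samples with a given retained set is a partial function from $X$ to $L$. Let $\rho$ return any extension of it. ∎

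## 5 Changing the Requirements

We now consider a stronger requirement on the reconstruction map, and then a weaker requirement on the compressor.

### 5.1 Proper Reconstruction

Chernikov (2026) shows that every VC class has a bounded proper scheme when side information is allowed and stability is not required. Properness and stability together can force unbounded size even for singletons; see the discussion in *Proper Sample Compression Requires Exponential Size* (2026). Theorem 2 identifies the exact obstruction.

Call a set of examples *inconsistent* if no concept contains it. Following Bousquet et al. (2020), the *dual Helly number* of $\mathcal H$ is the least $r$ such that every inconsistent set, finite or infinite, has an inconsistent subset of size at most $r$. The class is *closed* if every inconsistent set has a finite inconsistent subset.

**Theorem 4 (Characterization of Proper Stable Compression).** *A class with VC dimension at most $d$ and dual Helly number at most $r$, where $r\ge2$, has a proper stable scheme of size at most $F(d,r)$. Conversely, a closed class with a proper stable scheme of size at most $k$ has VC dimension at most $2k$ and dual Helly number at most $2k+1$.*

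*Proof.* For the first claim, take $\Gamma$ from Theorem 2. No set $V(T)$ has an inconsistent subset of size at most $r$. So some concept contains $V(T)$, and we let $\rho(T)$ be such a concept.

For the converse, the bound on the VC dimension is a special case of Theorem 5 below. The other bound follows from the known counting argument for singletons. Let $E$ be a minimal finite inconsistent set, and put $S_e=E\setminus\{e\}$ for $e\in E$. Each $S_e$ is a sample. Suppose that $e\ne e'$, $e'\notin\Gamma(S_e)$, and $e\notin\Gamma(S_{e'})$. Stability gives
$$\Gamma(S_e)=\Gamma(E\setminus\{e,e'\})=\Gamma(S_{e'}).$$
The concept reconstructed from this set contains $S_e\cup S_{e'}=E$, which is impossible. Therefore $\binom{|E|}{2}\le\sum_{e}|\Gamma(S_e)|\le k|E|$, and so $|E|\le2k+1$. In a closed class, every inconsistent set contains a minimal finite one. ∎

### 5.2 Random Attention

An *attention rule* assigns to each sample $S$ a probability distribution $\mu(\cdot\mid S)$ on its subsets. As in Cattaneo et al. (2020), the rule is *monotonic* if
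$$\mu(T\mid S)\le\mu(T\mid S\setminus\{e\})\qquad\text{whenever }T\subseteq S\text{ and }e\in S\setminus T.$$
Call it *decodable* if there is a map $\rho$ into $\{0,1\}^X$ such that $S\subseteq\rho(T)$ whenever $\mu(T\mid S)>0$. Stable schemes are the deterministic rules with both properties. Allowing random attention does not enlarge the family of classes that can be compressed to bounded size.

**Theorem 5 (Characterization of Monotonic Compression).** *For a binary concept class, the following are equivalent.*

*(a) Its VC dimension is finite.*

*(b) It has a stable compression scheme of finite size.*

*(c) It has a monotonic, decodable attention rule with $k=\sup_S\sum_T|T|\,\mu(T\mid S)<\infty$.*

*Under (c), the VC dimension is at most $2k$.*

*Proof.* Theorem 3 shows that (a) implies (b). A stable scheme gives (c) by putting probability one on $\Gamma(S)$.

Assume (c), and let $E$ be a finite shattered set. Take two labelings $S^0,S^1$ of $E$ that differ only at $x$, and put $R=S^0\cap S^1$. By decodability, no $T\subseteq R$ has positive probability under both $S^0$ and $S^1$. Monotonicity then gives
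$$\sum_{T\subseteq R}\mu(T\mid S^0)+\sum_{T\subseteq R}\mu(T\mid S^1)\le\sum_{T\subseteq R}\mu(T\mid R)=1.$$
So the probabilities of retaining the example at $x$, under $S^0$ and under $S^1$, add up to at least one. Summing over the $|E|\,2^{|E|-1}$ such pairs gives $2^{|E|}k\ge|E|\,2^{|E|-1}$. Hence $|E|\le2k$. ∎

## 6 Conclusion

We showed that finite VC dimension is sufficient for stable compression of bounded size. The construction treats stability as a restriction on attention and uses cutoffs in contour sets to serve many preferences with one bounded filter. It also bounds the information complexity of consistent learning and determines when a closed class has a proper stable scheme. The quantitative problem is not settled here. Our bound is a tower because both the bundle sizes and the number of preferences grow exponentially from one stage to the next. In particular, it does not answer the question of Hanneke and Shaeiri (2026) about size $O(d^2)$, nor does it give CMI $O(d)$.

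## Appendix: Omitted Proofs

### A.1 Proof of Lemma 1

Fix a linear order on $U$. We use induction on $m$, for all families $\mathcal G$ at once.

Let $m=0$. If $\emptyset\in\mathcal G$, let $\Gamma_{A,B}$ select the first element of $S\cap A$, and set $w_{A,B}(S)=1$ exactly when $S\cap A\neq\emptyset$. Then (ii) holds with $G=\emptyset$, and (iii) is vacuous. If $\emptyset\notin\mathcal G$, let $\Gamma_{A,B}$ select the first element of $S\cap B$, and set $w_{A,B}(S)=1$ exactly when $S\cap B=\emptyset$. Then (iii) holds with $G=\emptyset$, and (ii) is vacuous. In both cases (i) holds, and the filter supports $w_{A,B}$ by Maximization.

Let $m\ge1$, and define
$$\mathcal G^0=\{G\subseteq[m-1]:G\in\mathcal G\},\qquad\mathcal G^1=\{G\subseteq[m-1]:G\cup\{m\}\in\mathcal G\}.$$
Apply the induction hypothesis to $u_1,\dots,u_{m-1}$ with each of these families. Denote the results by $(\Gamma^0,w^0)$ and $(\Gamma^1,w^1)$. For $t\in[N]$, let $U_t=\{a\in U:u_m(a)\ge t\}$, and put
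$$p_t(S)=w^0_{A,\,B\cap U_t}(S),\qquad q_t(S)=w^1_{A\cap U_t,\,B}(S).$$
By (i) for $w^0$ and $w^1$, the value $p_t(S)$ is nondecreasing in $t$ and $q_t(S)$ is nonincreasing in $t$. Define
$$w_{A,B}(S)=\min_{t\in[N]}\max\{p_t(S),q_t(S)\}.$$
No $p_t$ or $q_t$ decreases when $A$ grows or $B$ shrinks, so (i) holds.

Let $\tau=\tau(S)$ be the number of indices $t$ with $p_t(S)=0$. Monotonicity in $t$ shows that $w_{A,B}(S)=1$ if $\tau=0$, and that $w_{A,B}(S)=q_\tau(S)$ if $\tau\ge1$. Set
$$\Gamma_{A,B}(S)=\Gamma^0_{A,\,B\cap U_\tau}(S)\ \cup\ \Gamma^0_{A,\,B\cap U_{\tau+1}}(S)\ \cup\ \Gamma^1_{A\cap U_\tau,\,B}(S),$$
omitting any term that involves $U_0$ or $U_{N+1}$. By Cutoff, the first two terms form a filter supporting $\tau$. By Sequential Attention, all three form a filter supporting $w_{A,B}$. Its size is at most $3\cdot3^{m-1}$. Every witness obtained below belongs to one of these three terms.

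To verify (ii), let $w_{A,B}(S)=1$ and $x\in S\cap B$.

- Suppose $u_m(x)>\tau$. Then $\tau<N$, $x\in B\cap U_{\tau+1}$, and $p_{\tau+1}(S)=1$. Property (ii) for $w^0$ gives a considered $a\in A$ and a set $G\in\mathcal G^0\subseteq\mathcal G$ with $a\succeq_Gx$.
- Suppose $u_m(x)\le\tau$. Then $\tau\ge1$ and $q_\tau(S)=1$. Property (ii) for $w^1$ gives a considered $a\in A\cap U_\tau$ and a set $G\in\mathcal G^1$ with $a\succeq_Gx$. Since $u_m(a)\ge\tau\ge u_m(x)$, we have $a\succeq_{G\cup\{m\}}x$, and $G\cup\{m\}\in\mathcal G$.

To verify (iii), let $w_{A,B}(S)=0$ and $x\in S\cap A$. Then $\tau\ge1$ and $p_\tau(S)=q_\tau(S)=0$.

- Suppose $u_m(x)\ge\tau$. Then $x\in A\cap U_\tau$. Property (iii) for $w^1$ gives a considered $b\in B$ and a set $G\subseteq[m-1]$ outside $\mathcal G^1$ with $b\succeq_{[m-1]\setminus G}x$. The set $G\cup\{m\}$ lies outside $\mathcal G$, and its complement in $[m]$ is $[m-1]\setminus G$.
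- Suppose $u_m(x)<\tau$. Property (iii) for $w^0$ gives a considered $b\in B\cap U_\tau$ and a set $G\subseteq[m-1]$ outside $\mathcal G^0$ with $b\succeq_{[m-1]\setminus G}x$. Then $G\notin\mathcal G$. Since $u_m(b)\ge\tau>u_m(x)$, we have $b\succeq_{[m]\setminus G}x$. ∎

### A.2 Proof of Lemma 3

We use downward induction on $i$. For $i=d+1$, take $Z_{d+1}=\emptyset$. If $\sigma$ is compatible with the empty set, then $\mathcal H_\sigma$ is nonempty and shatters the empty set.

Suppose that $Z_i$ has been constructed for some $i\ge1$. Put $t=2^{n_i}$ and $W_0=Z_i$. For $j=1,\dots,t$, let $B_j\subseteq T_i$ be the set given by Lemma 2 for stage $i$ and $Z=W_{j-1}$, and put $W_j=W_{j-1}\cup B_j$. By induction on $j$, we have $W_j\subseteq T$ and
$$|W_j|+1\le(2r+1)(|W_{j-1}|+1)\le(2r+1)^jn_i\le n_{i-1}\le n.$$
So each use of Lemma 2 is valid. Set $Z_{i-1}=W_t$. None of these sets depends on a labeling $\sigma$.

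Now let $\sigma\in\{0,1\}^{Y_{i-1}}$ be compatible with $W_t$, and hence with every $W_j$. For $j=0,\dots,t$, let $g_j$ be the first concept containing $\sigma\cup W_j$, and let $\sigma_j$ be its restriction to $Y_i$. The labeling $\sigma_j$ extends $\sigma$. It is compatible with $Z_i$, because $g_j$ contains both. By the induction hypothesis, $\mathcal H_{\sigma_j}$ shatters some $E_j\subseteq\operatorname{dom}(Z_i)$ with $d+1-i$ points.

The set $\operatorname{dom}(Z_i)$ has at most $t$ subsets, and there are $t+1$ indices. Hence $E_j=E_\ell$ for some $j<\ell$. Call this set $E$. By Lemma 2, $g_j$ does not contain $B_{j+1}$. On the other hand, $B_{j+1}\subseteq W_\ell\subseteq g_\ell$. So $g_j$ and $g_\ell$ differ at a point
$$x\in\operatorname{dom}(B_{j+1})\subseteq Y_i\cap\operatorname{dom}(Z_{i-1}).$$
Since $x\in Y_i$, all members of $\mathcal H_{\sigma_j}$ give $x$ one label, and all members of $\mathcal H_{\sigma_\ell}$ give it the other. In particular, $x\notin E$. Both subclasses shatter $E$ and lie in $\mathcal H_\sigma$. Therefore $\mathcal H_\sigma$ shatters $E\cup\{x\}$, which is a subset of $\operatorname{dom}(Z_{i-1})$ with $d+2-i$ points. ∎

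### A.3 Completion of the Proof of Theorem 2

*Arbitrary domains.* We use compactness, as Ben-David and Litman (1998) do for ordinary compression. For each finite $Y\subseteq X$, the restriction of $\mathcal H$ to $Y$ has VC dimension at most $d$. Its samples are the samples of $\mathcal H$ with domain inside $Y$. Let $\Gamma^Y$ be the filter that Algorithm 1 gives for this restriction.

Choose an ultrafilter $\mathcal U$ on the collection of finite subsets of $X$ that contains $\{Y:Y\supseteq Y'\}$ for every finite $Y'\subseteq X$. A sample $S$ has finitely many subsets, so exactly one $T\subseteq S$ satisfies
$$\{Y\supseteq\operatorname{dom}(S):\Gamma^Y(S)=T\}\in\mathcal U.$$
Define $\Gamma(S)$ to be this $T$. For any finitely many samples, there is then a finite $Y$ containing their domains such that $\Gamma$ and $\Gamma^Y$ agree on all of them. A violation of the size bound, of the filter property, or of the conclusion about $V(T)$ involves at most $r$ samples. It would therefore be a violation for some $\Gamma^Y$, which Section 4 excludes.

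*The size for $r=2$.* From (1), $\log_2n_{i-1}=\log_2n_i+2^{n_i}\log_25\le2^{n_i+2}$. Hence
$$n_{i-1}+3\le2^{2^{n_i+3}}.$$
Since $n_{d+1}+3=4=\operatorname{tow}(2)$, it follows that $n+3\le\operatorname{tow}(2d+4)$.

Put $K_i=\operatorname{tow}(2d+4+3i)$. We show by induction that $k_i<K_i$. This holds for $i=0$. Suppose it holds for $i-1$, and write $K=K_{i-1}$, so that $K\ge16$ and $n\le K$. Let $m=2^{k_{i-1}}\le2^{K-1}$ and $a=2^{2^{K-1}+1}$. Because $3^m\le2^{2m}\le2^{2^m}$, we have $C(m)\le2^{2^{m+1}}\le2^a$. By (2),
$$k_i<K+K^2\,2^a\le2^{2a}\le2^{2^{2^K}}=K_i.$$
Therefore $F(d,2)=k_{d+1}<\operatorname{tow}(5d+7)$. ∎

### A.4 Proof of Corollary 1

Let $(\Gamma,\rho)$ be a stable scheme of size at most $k$, and let $\mathcal A(S)=\rho(\Gamma(S))$. Condition on the array $\mathbf e$, and put $T=\Gamma(S_\xi)$. Call an index $j$ *essential for $\xi$* if $e_{j,\xi_j}$ belongs to $T$ and differs from every $e_{\ell,\xi_\ell}$ with $\ell\ne j$. At most $k$ indices are essential for each $\xi$.

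Let $\xi^{(j)}$ be $\xi$ with coordinate $j$ flipped. Suppose that $j$ is essential for neither $\xi$ nor $\xi^{(j)}$. Then both retained sets lie in $R=\{e_{\ell,\xi_\ell}:\ell\ne j\}$, and by stability both equal $\Gamma(R)$.

Write $\xi_{-j}$ for the coordinates other than $j$. Data processing and the independence of the coordinates of $\xi$ give, in bits,
$$I(\mathcal A(S_\xi);\xi)\le I(T;\xi)\le\sum_{j=1}^sI(T;\xi_j\mid\xi_{-j})\le\sum_{j=1}^s\mathbb P\big[\Gamma(S_\xi)\ne\Gamma(S_{\xi^{(j)}})\big]\le2k.$$
Average over $\mathbf e$ and apply Theorem 3. ∎
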